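\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

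\title[Strong Artin conjecture in dimension three]{Strong Artin Conjecture in Dimension Three over Imaginary Quadratic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every irreducible three-dimensional Artin representation of an imaginary quadratic field is automorphic, with no solvability hypothesis. This includes the projective images \(\PSL(2,7)\) and \(A_6\). The arithmetic input is the recent proof of Artin's holomorphy conjecture, which controls only twists by characters of finite order. The new ingredient is a converse theorem for \(\GL_3\), valid over every number field, in which the twisting characters are unramified at all archimedean places. We also obtain the Artin--Weil conjecture in dimension three over imaginary quadratic fields, and some non-solvable cases in dimensions six and eight.
\end{abstract}

\maketitle
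\tableofcontents

\section{Introduction}

Let \(\Gamma_F\) be the absolute Galois group of a number field \(F\). According to the \textbf{strong Artin conjecture}, every irreducible Artin representation \(\rho:\Gamma_F\to\GL_n(\C)\) comes from a cuspidal automorphic representation of \(\GL_n(\A_F)\), in the sense that Frobenius classes and Satake parameters agree at almost all places. For \(n=2\) and solvable image this is the theorem of Langlands \cite{Lan80} and Tunnell \cite{Tun}.

When \(n=3\), the imprimitive representations were treated by Jacquet, Piatetski-Shapiro and Shalika \cite[\S14]{JPSS79}. By Blichfeldt's classification \cite{Bli}, the projective image of a primitive one is among
\[
H_{36},\quad H_{72},\quad H_{216},\quad A_5,\quad \PSL(2,7),\quad A_6 .
\]
The first two cases follow from an argument of Lapid \cite{Lap} and the adjoint lifting of Gan \cite{Gan}. Wang \cite[Theorem 1.1]{Wang} recently settled the Hessian group \(H_{216}=C_3^2\rtimes\SL(2,3)\), and so proved the conjecture for all three-dimensional representations with solvable image. These proofs descend along cyclic extensions inside the field cut out by the projective representation. For the three simple groups there is no such extension.

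The other classical approach is through converse theorems. It has become available because of the following result.

\begin{theorem}[Artin holomorphy, {\cite[Theorem 1.1]{Liu}}]\label{holo}
For every number field \(F\) and every non-trivial irreducible Artin representation \(\rho\) of \(\Gamma_F\), the completed \(L\)-function \(\Lambda(s,\rho)\) is entire.
\end{theorem}

We quote this from a preprint of Liu, whose proofs build on work of OpenAI. As recorded there, a proof was announced by Alp\"oge and a collaborator, and another was given by Chen.

The converse theorem for \(\GL_3\) \cite[Theorem 13.6]{JPSS79} asks that \(\Lambda(s,\rho\otimes\chi)\) be entire for \emph{every} Hecke character \(\chi\). Over \(\Q\), every \(\chi\) has finite order up to a power of the norm, so Theorem \ref{holo} gives the strong Artin conjecture in dimension three at once. Over any other field there are further Hecke characters, about which Theorem \ref{holo} says nothing. It is known that the twists may be taken unramified at finitely many \emph{finite} places \cite{JL, JPSS79, CPS99}, but this does not remove the characters of infinite order. Such characters are also needed by Booker and Krishnamurthy \cite{BK} in their extension to number fields of Booker's theorem \cite{Boo} for \(\GL_2\).

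\subsection{Main result}

We remove the solvability hypothesis from the theorem of Wang over imaginary quadratic fields.

\begin{theorem}\label{main}
Let \(F\) be an imaginary quadratic field and let \(\rho:\Gamma_F\to\GL_3(\C)\) be an irreducible Artin representation. Then there is a cuspidal automorphic representation of \(\GL_3(\A_F)\) that corresponds to \(\rho\) at every place of \(F\).
\end{theorem}

Call a Hecke character \textbf{unramified at infinity} if it is trivial on the maximal compact subgroup of \((F\otimes\R)^\times\). Over an imaginary quadratic field, such a character has finite order up to a power of the norm. Theorem \ref{main} is therefore obtained by combining Theorem \ref{holo} with the next statement, whose proof does not use Theorem \ref{holo}.

\begin{theorem}\label{criterion}
Let \(F\) be any number field and let \(\rho:\Gamma_F\to\GL_3(\C)\) be an irreducible Artin representation. Suppose that \(\Lambda(s,\rho\otimes\chi)\) is entire for every Hecke character \(\chi\) unramified at infinity. Then there is a cuspidal automorphic representation of \(\GL_3(\A_F)\) that corresponds to \(\rho\) at every finite place.
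\end{theorem}

One would like Theorem \ref{main} for every number field, and we do not prove this. If \(F\) has more than one archimedean place, the hypothesis of Theorem \ref{criterion} still involves twists that Theorem \ref{holo} does not cover.

Section 2 collects the facts we need about Whittaker functions and the two sums \(U\) and \(V\) on which the converse theorems of \cite{JPSS79, CPS99} are based. In Section 3 we prove our converse theorem. The restricted twists give \(U=V\) only on certain archimedean vectors, which we call radial. When twists are restricted at a finite place, one continues by generating a congruence subgroup, and this step has no archimedean counterpart. Instead we average the translates of \(U\) over rational points of \(\mathbb{P}^2\) of large height. The averages are automorphic by construction, and a Rankin--Selberg bound keeps them in a compact set. Two applications of the identity \(U=V\) then show that their limit is non-zero and generates the prescribed representation at the finite places. The averaging is modelled on the residue of the mirabolic Eisenstein series in \cite{JS}, and on its use by Zagier \cite{Zag} to equidistribute closed horocycles. Section 4 deduces Theorems \ref{main} and \ref{criterion}, and Section 5 gives some consequences.

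\section{Preliminaries and notations}

\subsection{Groups and correspondences}

Let \(F\) be a number field of degree \(d\), with ring of integers \(\OO\) and adeles \(\A=F_\infty\times\A_f\). We say that a representation \(\rho\) of \(\Gamma_F\), or of the Weil group \(W_F\), is \textbf{automorphic} if some automorphic representation matches it at almost all places under the local Langlands correspondence \cite{HT, Hen}. If it matches at all places, \(\rho\) is \textbf{strongly automorphic}.

Put \(G=\GL_3\), acting on row vectors from the right, and let \(e_3=(0,0,1)\). Let \(Z\) be the centre, \(D\) the diagonal torus, and \(N\) the upper triangular unipotent subgroup, with elementary matrices \(n_{ij}(x)\). Let \(P\) and \(Q\) be the standard parabolic subgroups of types \((2,1)\) and \((1,2)\), and let \(P_0\subset P\) be the stabilizer of \(e_3\). We write \(N_2\subset B_2\) for the upper triangular unipotent and Borel subgroups of \(\GL_2\). We shall use the elements
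\[
p(b)=\begin{pmatrix}0&1&0\\1&b&0\\0&0&1\end{pmatrix}\in P,\qquad
q(c)=\begin{pmatrix}1&0&0\\0&0&1\\0&1&c\end{pmatrix}\in Q,\qquad
m(y)=\diag(1,y,1).
\]
They satisfy
\begin{equation}\label{cell}
e_3\,q(c)\,p(b)=(1,b,c).
\end{equation}
Fix a non-trivial character \(\psi\) of \(F\backslash\A\), and regard it as the character \(n\mapsto\psi(n_{12}+n_{23})\) of \(N(\A)\). The quotient \(F\backslash\A\) has volume one.

\subsection{Whittaker functions}

In Sections 2 and 3, \(\Pi=\Pi_\infty\otimes\Pi_f=\bigotimes_v\Pi_v\) is an irreducible admissible representation of \(G(\A)\). We assume that every \(\Pi_v\) is tempered, hence unitary and generic, and that the central character \(\omega\) is trivial on \(F^\times\). By \(\Pi_\infty\) we mean the Fr\'echet space of smooth vectors. The \(\psi\)-Whittaker function of a local or global vector \(\zeta\) is denoted \(W_\zeta\). We use four standard facts.

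\smallskip\noindent
\textbf{(W1) Bounds} (\cite[\S\S2, 12]{JPSS79}, \cite[\S3]{Jac09}, \cite[\S15.2]{Wal}).
Write an Iwasawa decomposition as \(g=nz\diag(y_1y_2,y_2,1)k\). For every \(M\) there is a continuous seminorm \(\nu\) on \(\Pi_\infty\) such that
\[
|W_\eta(g)|\le\nu(\eta)\prod_{v\mid\infty}\prod_{i=1,2}|y_i|_v^{3/4}(1+|y_i|_v)^{-M}
\qquad(\eta\in\Pi_\infty,\ g\in G(F_\infty)).
\]
For \(\xi\in\Pi_f\), the function \(W_\xi\) vanishes unless \((y_1,y_2)\) lies in a fixed compact subset of \(\A_f^2\), and it is \(O(|y_1y_2|^{-A})\) for some \(A>0\).

\smallskip\noindent
\textbf{(W2) Rankin--Selberg integrals} (\cite[Part I, \S\S1--2]{JS}).
Let \(v\) be finite and let \(W\) be a Whittaker function of \(\Pi_v\). The integral
\[
\int_{N(F_v)\backslash G(F_v)}|W(g)|^2\,\mathbf 1_{\OO_v^3}(e_3g)\,|\det g|^s\,dg
\]
converges for \(s\ge1\). For normalized unramified data it equals \(L(s,\Pi_v\times\Pi_v^\vee)\).

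\smallskip\noindent
\textbf{(W3) Local functional equation} (\cite[Theorem 2.7]{JPSS83}, \cite[\S2]{Jac09}).
For any place \(v\), a Whittaker function \(W\) of \(\Pi_v\) and a unitary character \(\chi\) of \(F_v^\times\), put
\begin{align*}
Z^+(s,W,\chi)&=\int_{F_v^\times}\int_{F_v}W(p(x)m(y))\,\chi(y)|y|^s\,dx\,d^\times y,\\
Z^-(s,W,\chi)&=\int_{F_v^\times}W(q(0)m(y))\,\chi(y)|y|^s\,d^\times y,
\end{align*}
with \(dx\) self-dual. These converge absolutely in a right and a left half-plane respectively, and
\[
\frac{Z^-(s,W,\chi)}{L(1-s,\Pi_v^\vee\otimes\chi^{-1})}
=\epsilon(s,\Pi_v\otimes\chi,\psi_v)\,\frac{Z^+(s,W,\chi)}{L(s,\Pi_v\otimes\chi)}.
\]
Both quotients are entire, and they equal \(1\) for normalized unramified data. The functions \(Z^\pm\) are bounded in vertical strips away from their poles. To compare with the references, let \(W'(g)=W(gp(0))\). Then \(Z^+\) is the \(\GL_3\times\GL_1\) integral of \(W'\) with one unipotent variable, and \(Z^-\) is the dual integral after the substitution \(y\mapsto y^{-1}\).

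\smallskip\noindent
\textbf{(W4) Kirillov model} (\cite[Proposition 5]{Jac10}; see also \cite{Kem}).
Let \(v\) be archimedean. For \(\eta\in\Pi_v\) put
\[
K_\eta(h)=W_\eta(\diag(1,h))\qquad(h\in\GL_2(F_v)).
\]
Every function in \(C_c^\infty(N_2(F_v)\backslash\GL_2(F_v),\psi_v)\) equals \(K_\eta\) for a unique smooth vector \(\eta\), which depends continuously on the function. The references use \(\diag(h,1)\). The two versions are exchanged by the automorphism \(g\mapsto w\,{}^tg^{-1}w\), where \(w\) is the long Weyl element.

\subsection{The two Whittaker sums}

For \(\zeta\in\Pi\) define
\[
U(\zeta)=\sum_{\gamma\in N_2(F)\backslash\GL_2(F)}W_\zeta(\diag(\gamma,1)),\qquad
V(\zeta)=\sum_{\gamma\in N_2(F)\backslash\GL_2(F)}W_\zeta(\diag(1,\gamma)).
\]
Let \(\|g\|\) be the usual height on \(G(\A)\).

\begin{lemma}\label{sums}
These series converge absolutely, and they have the following properties.
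\begin{enumerate}
\item For each \(\xi\in\Pi_f\) there are \(C>0\) and a continuous seminorm \(\nu\) on \(\Pi_\infty\) such that
\[
|U(\Pi(g)(\eta\otimes\xi))|+|V(\Pi(g)(\eta\otimes\xi))|\le\nu(\eta)\|g\|^C
\qquad(\eta\in\Pi_\infty,\ g\in G(\A)).
\]
The same bound holds for the sums of absolute values.
\item \(U\) is invariant under \(P(F)\), and \(V\) is invariant under \(Q(F)\).
\item The \(\psi\)-Whittaker coefficient of \(g\mapsto V(\Pi(g)\zeta)\) is \(W_\zeta\).
\end{enumerate}
\end{lemma}

\begin{proof}
By (W1), for any sufficiently large \(m_1,m_2\) there is a continuous seminorm \(\nu\) with
\[
\sum_{a\in Z(F)\backslash D(F)}|W_{\eta\otimes\xi}(ag)|\le\nu(\eta)\,|y_1|^{-m_1}|y_2|^{-m_2}.
\]
Summing the right side over \(B_2(F)\backslash\GL_2(F)\) gives an Eisenstein series on the Levi subgroup of \(P\) or \(Q\). It converges if \(m_2>2m_1+2\) in the first case and if \(m_1>2m_2+2\) in the second, and it then has moderate growth. This proves (1).

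The two series run over \(Z(F)N(F)\backslash P(F)\) and \(Z(F)N(F)\backslash Q(F)\), which gives (2). For (3), integrate first over the unipotent radical of \(Q\) and then over \(n_{23}\). Only the term \(\gamma=1\) survives.
\end{proof}

\section{A converse theorem with twists unramified at infinity}

We say that \(\Lambda(s,\Pi\otimes\chi)=\prod_vL(s,\Pi_v\otimes\chi_v)\) is \textbf{nice} if it and \(\Lambda(s,\Pi^\vee\otimes\chi^{-1})\) are entire, are bounded in vertical strips, and satisfy
\[
\Lambda(s,\Pi\otimes\chi)=\epsilon(s,\Pi\otimes\chi)\,\Lambda(1-s,\Pi^\vee\otimes\chi^{-1}).
\]
Let \(S\) be a finite set of places containing the archimedean places and those where \(\Pi\) ramifies.

\begin{theorem}[Converse Theorem]\label{converse}
Let \(F\) be a number field. Let \(\Pi\) be an irreducible admissible representation of \(\GL_3(\A)\), with tempered local components and central character trivial on \(F^\times\). Assume that
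\begin{enumerate}
\item[(a)] \(\Lambda(s,\Pi\otimes\chi)\) is nice for every Hecke character \(\chi\) unramified at infinity;
\item[(b)] \((s-1)L^S(s,\Pi\times\Pi^\vee)\) is bounded for \(1<s\le2\).
\end{enumerate}
Then there is a unitary cuspidal automorphic representation \(\pi\) of \(\GL_3(\A)\) such that \(\pi_v\cong\Pi_v\) for every finite place \(v\).
\end{theorem}

We assume (a) and (b) for the rest of the section.

\subsection{Radial vectors}

\begin{definition}
Let \(v\) be archimedean. A vector \(\eta\in\Pi_v\) is \textbf{radial} if
\[
K_\eta(\diag(1,u)h)=K_\eta(h)
\]
for all \(u\in F_v\) with \(|u|=1\) and all \(h\in\GL_2(F_v)\) with \(h_{11}=0\). A vector in \(\Pi_\infty\) is radial if it is a tensor product of local radial vectors.
\end{definition}

The condition \(h_{11}=0\) is preserved by right multiplication by \(B_2\). Hence the set of radial vectors is stable under \(\diag(1,B_2(F_\infty))\).

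The proof of the next proposition is that of the classical converse theorem. The only addition is that a radial vector does not see the characters we have excluded.

\begin{proposition}\label{UV}
If \(\eta\in\Pi_\infty\) is radial, then \(U(\eta\otimes\xi)=V(\eta\otimes\xi)\) for every \(\xi\in\Pi_f\).
\end{proposition}

\begin{proof}
We may assume that \(\zeta=\eta\otimes\xi\) is a pure tensor. For a row vector \(r\in\A^2\) put \(n(r)=n_{12}(r_1)n_{13}(r_2)\). For a column vector \(\beta\in F^2\) put
\[
U^\beta(\zeta)=\int_{(F\backslash\A)^2}U(\Pi(n(r))\zeta)\,\psi(-r\beta)\,dr,
\]
and define \(V^\beta\) in the same way. These are the Fourier coefficients of two continuous functions of \(r\), so it suffices to prove \(U^\beta(\zeta)=V^\beta(\zeta)\) for all \(\beta\). We compute them using
\begin{align*}
W_\zeta(\diag(\gamma,1)n(r))&=\psi(\gamma_{21}r_2)\,W_\zeta(\diag(\gamma,1)n_{12}(r_1)),\\
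W_\zeta(\diag(1,\gamma)n(r))&=\psi((r\gamma^{-1})_1)\,W_\zeta(\diag(1,\gamma)).
\end{align*}

Suppose that \(\beta_2=0\). In both series the integral over \(r_2\) retains the terms with \(\gamma_{21}=0\). In both it gives \(\sum_{a\in Z(F)\backslash D(F)}W_\zeta(a\,n_{12}(r_1))\). Hence \(U^\beta(\zeta)=V^\beta(\zeta)\).

Suppose that \(\beta_2\ne0\). For \(h\in B_2(F)\) we have \(U^\beta(\zeta)=U^{h\beta}(\Pi(\diag(1,h))\zeta)\), and likewise for \(V\). The translated vector is again radial at infinity, so we may assume that \(\beta={}^t(0,1)\). The terms retained are now \(\gamma=\left(\begin{smallmatrix}0&a\\1&b\end{smallmatrix}\right)\) for \(U\) and \(\gamma=\left(\begin{smallmatrix}0&1\\a&0\end{smallmatrix}\right)\) for \(V\), where \(a\in F^\times\) and \(b\in F\). Combining the sum over \(b\) with the integral over \(r_1\), we get
\[
U^\beta(\zeta)=\sum_{a\in F^\times}\int_\A W_\zeta(p(x)m(a))\,dx,\qquad
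V^\beta(\zeta)=\sum_{a\in F^\times}W_\zeta(q(0)m(a)).
\]
Consider the continuous functions \(f^+(y)=U^\beta(\Pi(m(y))\zeta)\) and \(f^-(y)=V^\beta(\Pi(m(y))\zeta)\) on \(F^\times\backslash\A^\times\). For a unitary Hecke character \(\chi\), their Mellin transforms unfold to
\[
\int_{F^\times\backslash\A^\times}f^\pm(y)\chi(y)|y|^s\,d^\times y=\prod_vZ^\pm(s,W_{\zeta_v},\chi_v),
\]
with absolute convergence for \(\pm\Real s\) large.

If \(\chi\) is unramified at infinity, then (a) and (W3) show that the two products continue to the same entire function. This function has finite order in vertical strips and is bounded on vertical lines far to the left and to the right. By Phragm\'en--Lindel\"of it is bounded in vertical strips.

Otherwise \(\chi_v\) is non-trivial on \(\{|u|=1\}\) for some archimedean \(v\). The function
\[
y\longmapsto W_{\eta_v}(q(0)m(y))=K_{\eta_v}\begin{pmatrix}0&1\\y&0\end{pmatrix}
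\]
is invariant under this group because \(\eta_v\) is radial. Hence \(Z^-(s,W_{\eta_v},\chi_v)=0\). By (W3), \(Z^+(s,W_{\eta_v},\chi_v)=0\) too, so both products vanish.

Thus for every \(\chi\) the two Mellin transforms continue to the same entire function, bounded in vertical strips. Mellin inversion \cite[Lemma 11.3.1]{JL} gives \(f^+=f^-\), and we take \(y=1\).
\end{proof}

We shall apply Proposition \ref{UV} twice in succession. For this we need a radial vector that is an integral of translates of other radial vectors.

\begin{lemma}\label{family}
There is a smooth compactly supported function \(c\mapsto\eta_c\) from \(F_\infty\) to \(\Pi_\infty\) such that
\begin{enumerate}
\item \(\Pi_\infty(q(c))\eta_c\) is radial for every \(c\in F_\infty\);
\item \(\eta=\int_{F_\infty}\eta_c\,dc\) is radial;
\item \(U(\eta\otimes\xi_1)\ne0\) for some \(\xi_1\in\Pi_f\).
\end{enumerate}
\end{lemma}

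\begin{proof}
We construct the family at one archimedean place \(v\), and then take the tensor product over these places. On the open subset \(h_{21}\ne0\) of \(N_2(F_v)\backslash\GL_2(F_v)\) we use the coordinates
\[
a=\frac{\det h}{h_{21}}\in F_v^\times,\qquad b=\frac{h_{22}}{h_{21}}\in F_v,\qquad y=\frac{\det h}{h_{21}^2}\in F_v^\times.
\]
Left multiplication by \(\diag(1,u)\) fixes \(a\), \(b\) and the first row of \(h\), and replaces \(y\) by \(y/u\).

Choose a non-zero \(\kappa\ge0\) in \(C_c^\infty(F_v^\times)\) that depends only on the absolute value, and put
\[
J(y)=\int_{F_v}\kappa(c)\,\psi_v(y/c)\,dc.
\]
Then \(J\) is continuous and depends only on \(|y|\), and \(J(0)>0\). Choose \(\phi\in C_c^\infty(F_v^\times\times F_v\times\R_{>0})\) such that \(\phi(a,b,|y|)J(y)\) is not identically zero. Define
\[
K_c(h)=\psi_v\Bigl(\frac{h_{11}}{h_{21}}+\frac{y}{c-b}\Bigr)\,\kappa(c-b)\,\phi(a,b,|y|),
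\]
extended by zero where \(h_{21}=0\) or \(b=c\). This function is smooth in \((c,h)\) and transforms by \(\psi_v\) under \(N_2(F_v)\). It is compactly supported in \(c\), and in \(h\) modulo \(N_2(F_v)\). By (W4), \(K_c=K_{\eta_c}\) for a smooth compactly supported family of vectors \(\eta_c\).

To prove (1), let \(h'_{11}=0\) and put \(h=h'\left(\begin{smallmatrix}0&1\\1&c\end{smallmatrix}\right)\). The Kirillov function of \(\Pi_v(q(c))\eta_c\) takes the value \(K_c(h)\) at \(h'\). We have \(h_{12}=ch_{11}\), so on the support of \(K_c\)
\[
\frac{h_{11}}{h_{21}}+\frac{y}{c-b}=\frac{ch_{11}-h_{12}}{ch_{21}-h_{22}}=0.
\]
Hence \(K_c(h)=\kappa(c-b)\phi(a,b,|y|)\) if \(h_{21}\neq0\), and \(K_c(h)=0\) otherwise. This value is unchanged when \(h'\) is multiplied on the left by \(\diag(1,u)\) with \(|u|=1\).

Integrating over \(c\) gives
\[
K_\eta(h)=\psi_v(h_{11}/h_{21})\,J(y)\,\phi(a,b,|y|).
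\]
This proves (2), and shows that \(K_\eta\ne0\).

Now let \(\eta\) denote the tensor product of these vectors, and suppose that (3) fails. Take a non-zero \(\xi\in\Pi_f\). By Proposition \ref{UV}, the function \(g\mapsto V(\Pi(g)(\eta\otimes\xi))\) vanishes on \(G(\A_f)\). It is continuous and left \(Q(F)\)-invariant, and \(Q(F)\) is dense in \(Q(F_\infty)\). So it vanishes on \(Q(F_\infty)G(\A_f)\). By Lemma \ref{sums}(3), so does \(W_{\eta\otimes\xi}\), which contradicts \(K_\eta\ne0\).
\end{proof}

\subsection{Automorphic averages}

Normalize the Haar measure on \(F_\infty\) so that \(\OO\) has covolume one. Embed \(\R_{>0}\) diagonally in \(Z(F_\infty)\), so that \(|\det t|=t^{3d}\), and put \(X=\R_{>0}G(F)\backslash G(\A)\). Let \(\Phi\) be the characteristic function of \(\widehat\OO^3\subset\A_f^3\).

Fix \(\xi\in\Pi_f\). For a smooth compactly supported function \(\Xi:F_\infty^3\to\Pi_\infty\), define
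\[
f(g)=\Phi(e_3g_f)\,U\bigl(\Pi(g)(\Xi(e_3g_\infty)\otimes\xi)\bigr),\qquad
\Theta(g)=\sum_{\gamma\in P_0(F)\backslash G(F)}f(\gamma g).
\]
The function \(f\) is left \(P_0(F)\)-invariant. The sum is indexed by the non-zero vectors \(e_3\gamma\in F^3\), and it is locally finite. For \(\lambda\in C_c^\infty((1,2))\) and \(T\ge1\), put
\[
\varphi_T(g)=\varphi_T[\Xi,\lambda](g)
=\frac1T\int_0^\infty\omega(t)^{-1}\,\Theta(tg)\,|\det tg|\;\lambda\Bigl(-\frac{\log|\det tg|}{T}\Bigr)\frac{dt}t.
\]
This is a smooth function on \(G(F)\backslash G(\A)\), and \(|\varphi_T|\) descends to \(X\). It is right invariant under a compact open subgroup of \(G(\A_f)\) that does not depend on \(T\).

\begin{proposition}\label{compact}
There is a constant \(C=C(\Xi,\xi,\lambda)\) such that, for every compact \(\Omega\subset X\),
\[
\limsup_{T\to\infty}\int_\Omega|\varphi_T(g)|^2\,dg\le C.
\]
Moreover, on each compact subset of \(G(\A)\), the function \(\varphi_T\) and each of its archimedean derivatives remain bounded as \(T\to\infty\).
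\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{RS}
\int_{P_0(F)\backslash G(\A)}|f(g)|^2|\det g|^s\,dg\ll\frac1{s-1}\qquad(1<s\le2).
\end{equation}
For \(\zeta\in\Pi\) put \(U_1(\zeta)=\sum_{a\in F^\times}W_\zeta(\diag(a,1,1))\), and let \(P_2\subset\GL_2\) be the stabilizer of \((0,1)\). Parseval's identity gives
\begin{align*}
\int_{(F\backslash\A)^2}|U(\Pi(n_{13}(x)n_{23}(x'))\zeta)|^2\,dx\,dx'&=\sum_{\gamma\in P_2(F)\backslash\GL_2(F)}|U_1(\Pi(\diag(\gamma,1))\zeta)|^2,\\
\int_{F\backslash\A}|U_1(\Pi(n_{12}(x))\zeta)|^2\,dx&=\sum_{a\in F^\times}|W_\zeta(\diag(a,1,1))|^2.
\end{align*}
Both \(e_3g\) and \(|\det g|\) are unchanged when \(g\) is multiplied on the left by an element of \(P_0(F)\) or \(N(\A)\). So the integral in \eqref{RS} unfolds to the product of
\[
\int_{N(F_\infty)\backslash G(F_\infty)}|W_{\Xi(e_3g)}(g)|^2|\det g|^s\,dg
\]
and
\[
\int_{N(\A_f)\backslash G(\A_f)}|W_\xi(g)|^2\,\Phi(e_3g)\,|\det g|^s\,dg.
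\]
In the first factor use the coordinates of (W1). The measure has density \(|y_1y_2|^{-2}\), and \(|\det g|=|z^3y_1y_2^2|\). The support of \(\Xi\) bounds every \(|z|_v\), and every continuous seminorm is bounded on the values of \(\Xi\). By (W1), the first factor is therefore bounded for \(1\le s\le2\). By (W2), the second factor is \(O(L^S(s,\Pi\times\Pi^\vee))\). Now \eqref{RS} follows from (b).

Let \(\mathcal B\subset F_\infty^3\) be a ball containing the support of \(\Xi\). Let \(r(g)\) be the number of non-zero \(x\in F^3\) with \(xg\in\mathcal B\times\widehat\OO^3\). This bounds the number of non-zero terms of \(\Theta(g)\). Counting lattice points shows that \(r(tg)|\det tg|\to\vol(\mathcal B)\) as \(t\to0\), locally uniformly in \(g\). The integral defining \(\varphi_T(g)\) is supported where
\[
e^{-2T}\le|\det tg|\le e^{-T},
\]
a range of measure \(T/(3d)\) for \(dt/t\). In this range \(|\det tg|\le e^2|\det tg|^{1+1/T}\). So for \(g\in\Omega\) and \(T\) large in terms of \(\Omega\), the Cauchy--Schwarz inequality gives
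\[
|\varphi_T(g)|^2\le\frac{C'}{T}\int_0^\infty\sum_{\gamma\in P_0(F)\backslash G(F)}|f(\gamma tg)|^2\,|\det tg|^{1+1/T}\,\frac{dt}t,
\]
with \(C'\) independent of \(\Omega\). The integral of the right side over all of \(X\) is bounded, by \eqref{RS} with \(s=1+1/T\). This proves the first assertion.

Right translation of \(\Theta\) by \(h\in G(F_\infty)\) replaces \(\Xi\) by \(x\mapsto\Pi_\infty(h)\Xi(xh)\). For \(Y\) in the Lie algebra of \(G(F_\infty)\), let \(Y\Xi\) be the derivative of this action, which is again smooth and compactly supported. Let \(\tau(Y)\) be the derivative of \(\log|\det|\) along \(Y\). Then
\[
Y\varphi_T[\Xi,\lambda]=\varphi_T[Y\Xi,\lambda]+\tau(Y)\,\varphi_T[\Xi,\lambda]-\frac{\tau(Y)}T\,\varphi_T[\Xi,\lambda'].
\]
By the first assertion, every derivative of \(\varphi_T\) remains bounded in \(L^2\) on compact sets. Sobolev's inequality gives the second assertion.
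\end{proof}

\subsection{The limit}

We now choose \(\Xi\). Let \(\eta_c\), \(\eta\) and \(\xi_1\) be as in Lemma \ref{family}. For \(\theta\in C_c^\infty(F_\infty^\times\times F_\infty)\), put
\[
\Xi(x_1,x_2,x_3)=\theta(x_1,x_2)\,\Pi_\infty(p(x_2/x_1))^{-1}\eta_{x_3/x_1}.
\]
This is smooth and compactly supported. Its integral over the last variable is
\[
\Xi'(x_1,x_2)=\theta(x_1,x_2)\,|x_1|\,\Pi_\infty(p(x_2/x_1))^{-1}\eta,
\]
where \(|x_1|=\prod_{v\mid\infty}|x_1|_v\). Let \(\eta_*\in\Pi_\infty\) be the integral of \(\Xi'\) over \(F_\infty^2\).

Put \(\xi_0=\Pi_f(p(0))^{-1}\xi_1\). The function \(b\mapsto U(\Pi_\infty(p(b))^{-1}\eta\otimes\xi_0)\) is continuous on \(F_\infty\). Since \(p(0)\in P(F)\), its value at \(0\) is \(U(\eta\otimes\xi_1)\ne0\). We fix a non-zero \(\theta\ge0\) supported so close to \((1,0)\) that
\begin{equation}\label{nonzero}
U(\eta_*\otimes\xi_0)\ne0.
\end{equation}

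\begin{proposition}\label{limit}
For this \(\Xi\), every \(\xi\in\Pi_f\) and every \(g\in G(\A_f)\),
\[
\lim_{t\to0}\ \omega(t)^{-1}\,\Theta(tg)\,|\det tg|=U(\eta_*\otimes\Pi_f(g)\xi).
\]
\end{proposition}

\begin{proof}
Put \(\xi'=\Pi_f(g)\xi\) and \(\mathcal L=F^3\cap\widehat\OO^3g^{-1}\). Then \(\mathcal L\) is a lattice in \(F_\infty^3\) of covolume \(|\det g|\). Only vectors \(x\in\mathcal L\) with \(x_1\ne0\) contribute to \(\Theta(tg)\). For such \(x\), write \(b=x_2/x_1\) and \(c=x_3/x_1\). By \eqref{cell}, any \(\gamma\in G(F)\) with \(e_3\gamma=x\) lies in \(P(F)q(c)p(b)\). Therefore
\[
\omega(t)^{-1}\Theta(tg)=\sum_{x\in\mathcal L,\ x_1\ne0}U\bigl(\Pi(q(c)p(b))(\Xi(tx)\otimes\xi')\bigr).
\]
The archimedean component of the argument of \(U\) is a multiple of \(\Pi_\infty(q(c))\eta_c\), which is radial. By Proposition \ref{UV} we may replace \(U\) by \(V\). Since \(V\) is invariant under \(q(c)\in Q(F)\), we obtain
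\begin{equation}\label{step1}
\omega(t)^{-1}\Theta(tg)=\sum_{x\in\mathcal L,\ x_1\ne0}V\bigl(\Pi(p(b))(\Xi(tx)\otimes\xi')\bigr).
\end{equation}

The functional applied to \(\Xi(tx)\) in \eqref{step1} no longer depends on \(x_3\), so we can sum over \(x_3\) inside \(\Pi_\infty\). Let \(\mathcal L'\) be the projection of \(\mathcal L\) to the first two coordinates, and let \(\mathcal L_3=\{x_3:(0,0,x_3)\in\mathcal L\}\). These are lattices, and the product of their covolumes is \(|\det g|\). For a fixed \(x'=(x_1,x_2)\in\mathcal L'\), the variable \(x_3\) runs over a coset of \(\mathcal L_3\). Since \(\Xi\) is smooth and compactly supported, Poisson summation gives
\[
t^d\covol(\mathcal L_3)\sum_{x_3}\Xi(tx',tx_3)=\Xi'(tx')+E_t(x'),
\]
where \(\nu(E_t(x'))=O(t^M)\) for every continuous seminorm \(\nu\) and every \(M\), uniformly in \(x'\).

The error \(E_t(x')\) vanishes unless \(\theta(tx')\ne0\). There are \(O(t^{-2d})\) such \(x'\). For each of them
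\[
\prod_v\max(1,|b|_v)=\prod_v\max(|x_1|_v,|x_2|_v)\ll t^{-d},
\]
so \(\|p(b)\|\) is bounded by a fixed power of \(1/t\) for small \(t\). By Lemma \ref{sums}(1), the total contribution of the errors tends to zero. Thus
\[
\omega(t)^{-1}\Theta(tg)|\det tg|
=t^{2d}\covol(\mathcal L')\sum_{x'\in\mathcal L',\ x_1\ne0}V\bigl(\Pi(p(b))(\Xi'(tx')\otimes\xi')\bigr)+o(1).
\]

The archimedean component of the argument of \(V\) is now a multiple of \(\eta\), which is again radial. So we may replace \(V\) by \(U\), and then drop \(p(b)\in P(F)\). The main term becomes
\[
t^{2d}\covol(\mathcal L')\sum_{x'\in\mathcal L'}U(\Xi'(tx')\otimes\xi').
\]
This is a Riemann sum for a continuous compactly supported function on \(F_\infty^2\). It tends to the integral of that function, which is \(U(\eta_*\otimes\xi')\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
Choose \(\lambda\) with integral \(3d\), and let \(\xi\in\Pi_f\). By Proposition \ref{limit}, \(\varphi_T(g)\) converges as \(T\to\infty\) for every \(g\in G(\A_f)\). It therefore converges on \(G(F)G(\A_f)\), which is dense in \(G(\A)\). By Proposition \ref{compact} the family is locally equicontinuous, so it converges locally uniformly on \(G(\A)\). The limit \(\varphi_\xi\) is a continuous function on \(G(F)\backslash G(\A)\) satisfying
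\begin{equation}\label{values}
\varphi_\xi(g)=U(\eta_*\otimes\Pi_f(g)\xi)\qquad(g\in G(\A_f)).
\end{equation}
It is square-integrable on \(X\), because the constant in Proposition \ref{compact} does not depend on \(\Omega\).

By density, \eqref{values} determines \(\varphi_\xi\). Hence \(\xi\mapsto\varphi_\xi\) is linear and \(G(\A_f)\)-equivariant. Also \(\varphi_\xi\) transforms by \(\omega\) under \(F^\times\A_f^\times\), and so under all of \(\A^\times\). The map is non-zero by \eqref{nonzero}. We have thus constructed an embedding
\[
\Pi_f\hookrightarrow L^2(G(F)\backslash G(\A),\omega).
\]

We claim that its image lies in the discrete spectrum. By \cite{Lan76}, the orthogonal complement of the discrete spectrum embeds in a countable sum of direct integrals. In each of them one induces the twists \(\sigma_\mu\) of a fixed discrete representation \(\sigma\) of a proper Levi subgroup. The parameter \(\mu\) runs, with Lebesgue measure, over the non-zero real vector space of unitary twists by powers of the norms of the blocks that are trivial on \(Z(\A)\). Choose a finite place \(v\notin S\) and a non-zero \(\xi\) fixed by \(G(\OO_v)\). Then \(\varphi_\xi\) is an eigenvector of the spherical Hecke algebra at \(v\). Its component in a given direct integral is supported on those \(\mu\) for which the induced representation is unramified at \(v\) with the Satake parameter of \(\Pi_v\). These \(\mu\) form a discrete set, so the component is zero. Since \(\Pi_f\) is irreducible, the claim follows.

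The image therefore has a non-zero projection to some irreducible constituent \(\pi\) of the discrete spectrum, and then \(\pi_f\cong\Pi_f\). By \cite{MW}, the discrete spectrum of \(\GL_3\) consists of cuspidal representations and characters. As \(\Pi_f\) is generic, \(\pi\) is cuspidal.
\end{proof}

\section{Automorphy of three-dimensional representations}

\begin{proof}[Proof of Theorem \ref{criterion}]
Let \(\Pi_v\) correspond to \(\rho|_{W_{F_v}}\) under the local Langlands correspondence, and put \(\Pi=\bigotimes_v\Pi_v\). Each \(\Pi_v\) is tempered because \(\rho\) has finite image. The central character is the Hecke character \(\det\rho\).

For every Hecke character \(\chi\) we have \(\Lambda(s,\Pi\otimes\chi)=\Lambda(s,\rho\otimes\chi)\), and the \(\epsilon\)-factors agree as well. This function is meromorphic and satisfies the required functional equation \cite[\S3.5]{Tate}. By Brauer induction it is a quotient of entire functions of finite order. If \(\chi\) is unramified at infinity, it is entire by hypothesis, hence itself of finite order. The functional equation and Phragm\'en--Lindel\"of then show that it is nice. This is condition (a) of Theorem \ref{converse}.

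Since \(\rho\) is irreducible, \(L^S(s,\Pi\times\Pi^\vee)=L^S(s,\rho\otimes\rho^\vee)\) has a simple pole at \(s=1\). This gives (b), and Theorem \ref{converse} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Here \(F_\infty^\times=\C^\times\) is the product of the unit circle and \(\R_{>0}\). If \(\chi\) is unramified at infinity, then \(\chi=\chi_0|\cdot|^{s_0}\), where \(s_0\in\C\) and \(\chi_0\) is trivial on \(\C^\times\). So \(\chi_0\) is a ray class character, and \(\rho\otimes\chi_0\) is a non-trivial irreducible Artin representation. By Theorem \ref{holo},
\[
\Lambda(s,\rho\otimes\chi)=\Lambda(s+s_0,\rho\otimes\chi_0)
\]
is entire. Theorem \ref{criterion} gives a unitary cuspidal \(\pi\) that corresponds to \(\rho\) at all finite places.

It remains to show that the parameter of \(\pi_\infty\) is trivial. Write it as a sum of three characters \(z\mapsto(z/\sqrt{z\bar z})^{k_j}(z\bar z)^{\nu_j}\) with \(k_j\in\mathbb Z\). Since \(\pi_\infty\) is unitary and generic, \(|\Real\nu_j|<1/2\) by \cite{Vog}. We have
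\[
L(s,\pi_\infty)=\prod_{j=1}^3\Gamma_\C(s+\nu_j+|k_j|/2),\qquad\Gamma_\C(s)=2(2\pi)^{-s}\Gamma(s).
\]
Comparing the functional equations of \(\pi\) and \(\rho\), we see that
\[
\frac{L(s,\pi_\infty)}{L(1-s,\pi_\infty^\vee)}\qquad\text{and}\qquad\frac{\Gamma_\C(s)^3}{\Gamma_\C(1-s)^3}
\]
have the same zeros and poles. The numerators have poles only in \(\Real s<1/2\), and the denominators only in \(\Real s>1/2\). So \(L(s,\pi_\infty)\) has the same poles as \(\Gamma_\C(s)^3\), with multiplicity. This forces \(\nu_j+|k_j|/2=0\) for each \(j\). The bound on \(\nu_j\) then gives \(k_j=0\) and \(\nu_j=0\).
\end{proof}

\begin{remark}
To use only twists of finite order over a general field, one would want Kirillov functions invariant under the whole identity component of the norm-one subgroup of \(F_\infty^\times\). When \(F\) has more than one archimedean place this group is not compact, and no non-zero vector has that invariance. This is where the argument stops.
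\end{remark}

\section{Weil group representations and higher dimensions}

Throughout this section \(F\) is imaginary quadratic. Theorem \ref{main} recovers, in dimension three, the twists of infinite order that are missing from Theorem \ref{holo}. The holomorphy statement below is the Artin--Weil conjecture in this case.

\begin{corollary}
Every irreducible continuous representation \(\rho:W_F\to\GL_3(\C)\) is strongly automorphic, and \(\Lambda(s,\rho)\) is entire.
\end{corollary}

\begin{proof}
If \(\rho\) is imprimitive, it is induced from a Hecke character of a cubic extension, and \cite[\S14]{JPSS79} applies. Otherwise \(\rho\) is the twist of an Artin representation by a Hecke character \cite[\S2.2]{Tate}, and we use Theorem \ref{main}. In both cases \(\Lambda(s,\rho)\) is the standard \(L\)-function of a cuspidal representation of \(\GL_3(\A)\).
\end{proof}

Wang passes from dimension three to dimension six by the tensor product lifting of Kim and Shahidi. The same step, and the adjoint lifting, now give non-solvable cases.

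\begin{corollary}
The strong Artin conjecture holds for the following irreducible Artin representations of \(\Gamma_F\):
\begin{enumerate}
\item those of the form \(\sigma\otimes\rho\), where \(\dim\rho=3\) and \(\sigma\) is two-dimensional and automorphic, for instance with solvable image;
\item those of dimension eight with image \(\PSL(2,7)\) or \(A_6\).
\end{enumerate}
\end{corollary}

\begin{proof}
In case (1), Theorem \ref{main} and \cite{KS} give a matching automorphic representation of \(\GL_6(\A)\).

In case (2), let \(H\) be the image and embed it irreducibly in \(\PGL_3(\C)\). Its adjoint action on \(\mathfrak{sl}_3\) has no invariants. The non-trivial irreducible degrees are \(3,3,6,7,8\) for \(\PSL(2,7)\) and \(5,5,8,8,9,10\) for \(A_6\), so this action is irreducible. The two characters of degree eight of \(A_6\) are Galois conjugate, so both arise in this way. By Tate's theorem \cite[\S6]{Ser}, the resulting projective representation of \(\Gamma_F\) lifts to an Artin representation \(\rho\). The given representation is then the adjoint of \(\rho\). It is automorphic by Theorem \ref{main} and the adjoint lifting of \cite{Gan}, in the general form recorded in \cite[\S1.1]{Tak}.

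In both cases we may take the matching representation to be isobaric. Its cuspidal summands are unitary, because the Satake eigenvalues are roots of unity. By irreducibility, its Rankin--Selberg \(L\)-function with its dual has a simple pole at \(s=1\). So there is only one summand \cite{JS}.
\end{proof}

\end{document}
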